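\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
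\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Global attraction to solitary waves for the Klein--Gordon field\\
in a nonlinear body with nonanalytic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study large solutions of the $\mathbf{U}(1)$-invariant cubic
Klein--Gordon equation in three dimensions, with the potential and the
nonlinearity confined to a compact body. Suppose that some piece of the
outer surface of the body, however small, is nowhere real-analytic, and
that the body is homogeneous and nonlinear near this piece. We prove that
then \emph{every solution bounded in the energy space} converges, in local
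energy seminorms, to the set of solitary waves $\phi(x)e^{-i\omega t}$.
There is no assumption of smallness or symmetry, no restriction on the
linear bound states, and no Fermi golden rule.

The omega-limit trajectories do not radiate, but this bounds their time
spectrum only outside the body. We show that they are analytic in time, and
hence solve an elliptic system with values in a Banach space. A regularity
theorem for the interfaces of such systems implies that \emph{every
frequency generated on a nonanalytic surface is present in the exterior
field}. By the Titchmarsh convolution theorem, only one frequency can then
occur.
\end{abstract}

\section{Introduction}
\label{sect-introduction}

The soliton resolution conjecture predicts that the localized part of a
bounded solution of a generic nonlinear dispersive equation settles down to
solitary waves. For Hamiltonian equations with a mass gap, most of what is
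known is perturbative. Sigal \cite{Sigal}, Soffer and Weinstein \cite{SW},
and Bambusi and Cuccagna \cite{BC} showed how small oscillations are
destroyed by resonance with the continuous spectrum, provided that a
nondegeneracy condition, the Fermi golden rule, holds. For large data one
can often separate a free wave from a localized remainder, as in the works
of Tao \cite{Tao} and of Soffer and Wu \cite{SofferWu}. The difficulty is
to identify this remainder. In particular, one has to exclude breathers, and
this is an open problem in general; see the discussion in \cite{MSW}.

In this paper we identify the remainder for the equation
\begin{equation}\label{KG}
\ddot\psi=\Delta\psi-m^2\psi-V(x)\psi-a(x)|\psi|^2\psi,
\qquad x\in\R^3,
\end{equation}
under an explicit geometric condition. Here $m>0$, the field $\psi(x,t)$ is
complex-valued, and $V$ and $a$ are bounded real functions with compact
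support. The basic example is a homogeneous body $K$ with a Kerr
nonlinearity:
\begin{equation}\label{body}
V=V_0\one_K,\qquad a=a_0\one_K,\qquad V_0\in\R,\quad a_0>0.
\end{equation}
When $V_0$ is large and negative, the body traps many linear modes, all of
which interact through the cubic term.

The condition is expressed in terms of the following notion.

\begin{definition}\label{def-analytic}
A boundary point of a closed set $K\subset\R^n$ is \emph{analytic} if, in
suitable Cartesian coordinates, $K$ coincides near this point with
$\{x_n\ge\gamma(x_1,\dots,x_{n-1})\}$ for a real-analytic function
$\gamma$.
\end{definition}

For a body \eqref{body} with connected complement, our main result is a
dichotomy. \emph{Either the analytic points are dense in $\p K$, or every
finite energy solution is attracted to the set $\bS$ of solitary waves:}
\begin{equation}\label{attraction}
\bigl(\psi(\cdot,t),\dot\psi(\cdot,t)\bigr)\longrightarrow\bS,
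\qquad t\to\pm\infty,
\end{equation}
in local energy seminorms. Thus a body that carries a breather must have a
real-analytic surface, apart from a closed nowhere dense subset.
Theorem~\ref{main-theorem} is more general: the coefficients are arbitrary
outside one small ball, and the nonlinearity may be focusing.

\begin{remark}
The result applies to smooth as well as to rough bodies. For instance, add
to the radius of a ball a small $C^\infty$ function that is supported in a
small cap and is nowhere analytic in that cap. This gives a smooth strictly
convex body for which \eqref{attraction} holds, for all $m$, $V_0$ and
$a_0$ simultaneously. A prism over the Koch snowflake and a product of three
Cantor sets of positive measure are further examples.
\end{remark}

\begin{remark}
We make no claim about piecewise analytic bodies, such as the ball itself,
or about the translation-invariant equation. Also, \eqref{attraction} is
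convergence to a set. We do not prove that a solution selects one solitary
wave.
\end{remark}

The earlier results closest to ours are the following.

\begin{enumerate}
\item
Attraction of type \eqref{attraction} was proved by Komech and Komech for
a nonlinearity concentrated at one point of the line \cite{KK07}, at
finitely many points \cite{KK10}, and for a mean field interaction
\cite{KK09}. Kopylova \cite{Kopylova} treated a point nonlinearity in
$\R^3$. In these models the nonlinearity depends on finitely many scalar
functions of time. The use of the Titchmarsh theorem to reduce a compact
time spectrum to one point is due to \cite{KK07}, and we use it in
Section~\ref{sect-spectral}.

\item
For a polynomial nonlinearity distributed in space, Comech \cite{Comech}
proved that solutions with compact time spectrum are solitary waves. That
paper also formulates the step needed to deduce global attraction: one must
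show that nonradiating solutions have compact time spectrum. Our result
implies this statement for the bodies considered here.

\item
Soliton resolution for large radial data is known for the energy-critical
wave equation \cite{DKM}, where there is no mass gap, and for the damped
Klein--Gordon equation \cite{BRS}, where the energy is a Lyapunov function.

\item
In linear scattering at a fixed frequency, Cakoni and Vogelius \cite{CV}
and Salo and Shahgholian \cite{SS} used free boundary theory to show that a
nonscattering body has a regular surface wherever the incident wave does not
vanish and the complement is not thin. This idea goes back to the work of
Williams \cite{Williams} on the Pompeiu problem. The confinement of a
generated harmonic inside a nonlinear body is studied, for a model with two
frequencies, in \cite{CHLV}.
\end{enumerate}

A nonlinearity that fills a volume differs from the models in (i) in an
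essential way. Absence of radiation gives no direct bound on the time
spectrum inside the body, because the waves emitted at different interior
points may cancel outside. We exclude such a cancellation by treating the
surface as a free boundary, as in (iv). The results in (iv) do not suffice
for this. Our source terms depend on the unknown solution, which has
infinitely many coupled frequencies, possibly a continuum of them, and
nothing is known in advance about where they vanish.

Several other known ideas enter the proof. Analyticity in time of
trajectories on attractors was established by Hale and Raugel \cite{HR} and
used for unique continuation by Joly and Laurent \cite{JL}; in our setting
we give a direct proof. The hodograph and reflection method is due to
Kinderlehrer, Nirenberg and Spruck \cite{KN,KNS}. The derivation of
analyticity from the implicit function theorem follows Angenent
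\cite{Angenent}, in the localized form used for example in \cite{KRS}.

\medskip
Section~\ref{sect-results} contains the precise statements. The omega-limit
trajectories are constructed in Section~\ref{sect-splitting}. Their
analyticity and their spectrum are studied in Section~\ref{sect-limit}, and
in Section~\ref{sect-spectral} we prove that they are solitary waves. The
regularity theorem for interfaces is proved in
Appendix~\ref{sect-interfaces}, which is independent of the other sections.

\section{Main results}
\label{sect-results}

\subsection*{Model}

Let $V,a\in L^\infty(\R^3)$ be real-valued and compactly supported. We write
\[
F(\psi)=-V\psi-a|\psi|^2\psi,\qquad \Psi=(\psi,\dot\psi).
\]
The \emph{body} $K$ is the essential support of $|V|+|a|$. Thus $K$ is
compact, and every ball centered at a point of $K$ meets $K$ in a set of
positive measure. We always understand $K$ in \eqref{body} in this sense.
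Let $\Omega$ be the unbounded component of $\R^3\setminus K$, and let
$B_R=\{|x|<R\}$.

\begin{definition}
\begin{enumerate}
\item
$\E=H^1(\R^3)\oplus L^2(\R^3)$ is the energy space, with the norm
\[
\norm{(\psi,\pi)}_\E^2
=\int_{\R^3}\bigl(|\pi|^2+|\nabla\psi|^2+m^2|\psi|^2\bigr)\,dx .
\]
\item
The seminorm $\norm{\cdot}_{\E,R}$ is given by the same integral over $B_R$.
We denote by $\E_{\rm loc}$ the space $\E$ with the topology of these
seminorms.
\end{enumerate}
\end{definition}

\subsection*{Well-posedness}

The map $F:H^1\to L^2$ is Lipschitz on bounded sets, since $H^1\subset L^6$.
By the classical theory \cite{Segal}, equation \eqref{KG} is therefore
locally well-posed in $\E$, and the energy
\[
\mathcal H(\Psi)=\frac12\norm{\Psi}_\E^2
+\int_K\Bigl(\frac12V|\psi|^2+\frac14a|\psi|^4\Bigr)dx
\]
is conserved. Suppose that
\begin{equation}\label{coercive}
a\ge0,\qquad V\ge-C_0a\quad\text{for some }C_0\ge0,
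\end{equation}
as is the case for \eqref{body}. Then the last integrand is at least
$-C_0^2a/4$. Hence every solution is global and belongs to $C_b(\R,\E)$,
the space of bounded continuous $\E$-valued functions.

\subsection*{Solitary waves and the main theorem}

\begin{definition}
A \emph{solitary wave} is a solution $\phi(x)e^{-i\omega t}$ of \eqref{KG}
with $\phi\in H^1(\R^3)$ and $\omega\in[-m,m]$. We denote by $\bS\subset\E$
the set of the corresponding pairs $(\phi,-i\omega\phi)$. It includes zero.
\end{definition}

\begin{remark}
In the case \eqref{body}, nonzero solitary waves exist as soon as
$-\Delta+V$ has a negative eigenvalue. Indeed, for $|\omega|<m$ the
functional
$\int\bigl(|\nabla\phi|^2+(m^2-\omega^2+V)|\phi|^2+\frac12a|\phi|^4\bigr)dx$
is coercive and weakly lower semicontinuous on $H^1$, and its minimum is
negative when $|\omega|$ is close to $m$.
\end{remark}

\begin{assumption}\label{assumption-a}
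There is an open ball $\cO\subset\R^3$ with the following properties.
\begin{enumerate}
\item $\cO\setminus K\subset\Omega$.
\item $V=V_0$ and $a=a_0$ almost everywhere on $K\cap\cO$, where $V_0$ and
$a_0\ne0$ are constants.
\item The set $\Gamma=\p K\cap\cO$ is nonempty and contains no analytic
point.
\end{enumerate}
\end{assumption}

\begin{theorem}[Main Theorem]\label{main-theorem}
Let Assumption~\ref{assumption-a} hold, and let
$\Psi\in C_b([0,\infty),\E)$ be a solution of \eqref{KG}. Then every
sequence $s_j\to+\infty$ has a subsequence along which $\Psi(s_j)$
converges in $\E_{\rm loc}$ to a point of $\bS$. In particular,
\begin{equation}\label{main}
\lim_{t\to+\infty}\ \inf_{\Phi\in\bS}\
\sum_{R=1}^\infty2^{-R}\norm{\Psi(t)-\Phi}_{\E,R}=0 .
\end{equation}
If \eqref{coercive} holds as well, this applies to all initial data in
$\E$, and in both directions of time.
\end{theorem}

If the body \eqref{body} has connected complement and its analytic points
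are not dense in $\p K$, then Assumption~\ref{assumption-a} holds. This
gives the dichotomy stated in the Introduction.

\begin{corollary}[Absence of breathers]\label{cor-breathers}
Let Assumption~\ref{assumption-a} hold.
\begin{enumerate}
\item
A solution $\Psi\in C(\R,\E)$ that is periodic up to a phase, or more
generally almost periodic, is a solitary wave.
\item
For a real-valued solution $\Psi\in C_b([0,\infty),\E)$, the convergence
\eqref{main} holds with $\bS$ replaced by the set of real static solutions.
\end{enumerate}
\end{corollary}

\subsection*{Strategy of the proof}

We consider limits $\beta(x,t)$ of the translates $\psi(x,s_j+t)$. Such a
limit equals both the retarded and the advanced potential of its own source
$F(\beta)$. Either representation implies that $\beta$ is analytic in time.
Together they imply that the set $\Sigma$ of the frequencies present in
$\Omega$ lies in $[-m,m]$.

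With the imaginary part of time as a fourth space variable, the equation
becomes elliptic. We then filter $\beta$ in time and apply the theorem of
the Appendix twice. First, if a frequency of $\Sigma$ were missing on a
piece of $\Gamma$, this piece would be a nodal set, and would contain
analytic points. Second, if $|\beta|^2\beta$ had a frequency outside
$\Sigma$ at a point of $\Gamma$, the surface would be a free boundary in an
obstacle problem, and would again contain analytic points.

So the whole of $\Sigma$ is seen on each piece of $\Gamma$, and there the
cubic term creates no further frequency. By the Titchmarsh theorem,
$\Sigma$ has at most one point. Elliptic unique continuation carries this
conclusion into the body.

\section{Removal of the free waves}
\label{sect-splitting}

Throughout, $R$ is an arbitrary radius with $K\cup\overline\cO\subset B_R$.
Constants may depend on $R$ and on the solution.

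\subsection*{Retarded and advanced potentials}

Let $W(t)$ be the unitary group of the free Klein--Gordon equation in $\E$.
The retarded and advanced fundamental solutions are
\begin{equation}\label{green}
G_+(x,t)=\frac{\delta(t-|x|)}{4\pi|x|}
-\frac{m}{4\pi}\,\one_{\{t>|x|\}}
\frac{J_1\bigl(m\sqrt{t^2-|x|^2}\bigr)}{\sqrt{t^2-|x|^2}},
\qquad G_-(x,t)=G_+(x,-t).
\end{equation}
For $|x|\le2R$, the Bessel term is bounded by $C(1+|t|)^{-3/2}$. When
$t\ge2R+1$, so are its first derivatives. Together with unitarity, this
gives
\begin{equation}\label{decay}
\norm{W(t)(0,v)}_{\E,R}\le C(1+|t|)^{-3/2}\norm{v}_{L^2},
\qquad \supp v\subset K .
\end{equation}
The same formula gives local decay for smooth compactly supported data.
Hence, by density,
\begin{equation}\label{free-decay}
\norm{W(t)\Phi}_{\E,R}\to0,\qquad t\to\infty,\quad\Phi\in\E .
\end{equation}

For $1\le q\le\infty$, and for $\mathsf T$ equal to $L^p$ or $H^1$, we use
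the norms
\[
\norm{u}_{q,\mathsf T}
=\sup_{\tau\in\R}\
\Bigl\Vert\,\norm{u(x,\cdot)}_{\mathsf T(\tau,\tau+1)}\Bigr\Vert_{L^q_x(B_R)} .
\]
Note that the norm in time is taken first. Let $f$ be supported in
$K\times\R$, with $\norm{f}_{2,L^2}<\infty$. We denote by $G_\pm f$ its
convolution with $G_\pm$, and set $\bG_\pm f=(G_\pm f,\p_tG_\pm f)$. Then
\begin{equation}\label{duhamel}
\begin{aligned}
\bG_+f(t)&=\int_{-\infty}^tW(t-s)(0,f(s))\,ds,\\
\bG_-f(t)&=-\int_t^\infty W(t-s)(0,f(s))\,ds .
\end{aligned}
\end{equation}
By \eqref{decay}, both integrals converge absolutely in each local energy
seminorm.

\begin{lemma}\label{lemma-potential}
For such $f$,
\begin{gather}
\sup_{t\in\R}\norm{\bG_\pm f(t)}_{\E,R}\le C\norm{f}_{2,L^2},
\label{est-energy}\\
\norm{G_\pm f}_{\infty,\mathsf T}\le C_q\norm{f}_{q,\mathsf T},
\qquad q>3/2 .
\label{est-sup}
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{decay} and \eqref{duhamel}. For the
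second, take the sign $+$ and fix $x\in B_R$. By Minkowski's inequality, the
contribution of the first term of \eqref{green} to
$\norm{G_+f(x,\cdot)}_{\mathsf T(\tau,\tau+1)}$ is at most
\[
\int_K\frac{\norm{f(y,\cdot)}_{\mathsf T(\tau-2R,\tau+1)}}{4\pi|x-y|}\,dy .
\]
The exponent conjugate to $q$ is less than $3$, so H\"older's inequality
bounds this by $C_q\norm{f}_{q,\mathsf T}$. The Bessel term contributes at
most $C\norm{f}_{1,\mathsf T}\int_0^\infty(1+s)^{-3/2}ds$. The other sign
follows by time reversal.
\end{proof}

\subsection*{Gain of integrability}

The map $F:H^1\to L^2$ is not compact. The next lemma makes up for this.

\begin{lemma}\label{lemma-gain}
Let $I=\R$ or $I=[0,\infty)$, and let $(v,\dot v)\in L^\infty(I,\E)$. Set
$f=F(v)$ for $t\in I$, and $f=0$ otherwise. Then $u=G_+f$ satisfies
\[
\norm{u}_{\infty,L^3}+\norm{u}_{5,L^\infty}<\infty .
\]
\end{lemma}

\begin{proof}
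On an interval of unit length, every $H^1$ function $z(t)$ satisfies
\begin{equation}\label{sup}
\sup|z|^p\le\int\bigl(|z|^p+p|z|^{p-1}|\dot z|\bigr)dt,\qquad p\ge1 .
\end{equation}
In the norms of $v$ we use only unit intervals contained in $I$. The Sobolev
inequality gives $\norm{v}_{6,L^6}<\infty$. Integrating \eqref{sup} with
$p=4$ over $x$, we get $\norm{v}_{4,L^\infty}<\infty$. By H\"older's
inequality,
\[
\norm{v}_{36/7,L^9}\le\norm{v}_{6,L^6}^{2/3}\,\norm{v}_{4,L^\infty}^{1/3}
<\infty .
\]
Hence $\norm{f}_{12/7,L^3}<\infty$. Since $12/7>3/2$, the bound
\eqref{est-sup} gives $\norm{u}_{\infty,L^3}<\infty$. Also
$\norm{f}_{2,L^2}<\infty$, so $\norm{u}_{2,H^1}<\infty$ by
\eqref{est-energy}. Finally, \eqref{sup} with $p=5/2$ and the
Cauchy--Schwarz inequality give
$\sup|z|^5\le C\norm{z}_{L^3}^3\norm{z}_{H^1}^2$. We apply this to
$z=u(x,\cdot)$ and integrate over $B_R$.
\end{proof}

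\subsection*{Compactness}

\begin{proposition}\label{prop-compact}
Let $\Psi\in C_b([0,\infty),\E)$ solve \eqref{KG}, and let $s_j\to+\infty$.
Along a subsequence,
\begin{equation}\label{limit}
\Psi(s_j+t)\to\bigl(\beta(\cdot,t),\dot\beta(\cdot,t)\bigr)
\quad\text{in }\E_{\rm loc},\qquad t\in\R,
\end{equation}
where $(\beta,\dot\beta)\in L^\infty(\R,\E)$ and
\begin{equation}\label{both}
\beta=G_+g=G_-g,\qquad g=F(\beta).
\end{equation}
In particular, $\beta$ solves \eqref{KG}.
\end{proposition}

\begin{proof}
Set $f=F(\psi)$ for $t\ge0$ and $f=0$ for $t<0$. For $t,T\ge0$,
\[
\Psi(t)=W(t)W(-T)\Psi(T)+\int_T^tW(t-s)(0,f(s))\,ds .
\]
Take first $T=0$. Then let $T\to\infty$ along a sequence for which
$W(-T)\Psi(T)$ has a weak limit $\Phi\in\E$. We obtain
\begin{equation}\label{two-splittings}
\Psi(t)=W(t)\Psi(0)+\bG_+f(t)=W(t)\Phi+\bG_-f(t),\qquad t\ge0 .
\end{equation}

The translates $\psi(x,s_j+t)$ are bounded in $H^1_{\rm loc}(\R^4)$. Along a
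subsequence they converge in $L^2_{\rm loc}(\R^4)$ to a function $\beta$
with $(\beta,\dot\beta)\in L^\infty(\R,\E)$. Put $u=G_+f$. By
\eqref{free-decay} and the Sobolev inequality, the translates of $\psi-u$
tend to zero in $L^6_{\rm loc}(\R^4)$. The translates of $u$ are bounded in
$L^8_{\rm loc}(\R^4)$, because Lemma~\ref{lemma-gain} gives
\[
\int_{B_R}\int_\tau^{\tau+1}|u|^8\,dt\,dx
\le\norm{u}_{\infty,L^3}^3\,\norm{u}_{5,L^\infty}^5<\infty .
\]
So the translates of $\psi$ converge to $\beta$ in $L^6_{\rm loc}(\R^4)$.
Consequently $f(x,s_j+t)\to g(x,t)$ in $L^2_{\rm loc}(\R^4)$, and these
functions are bounded in $L^\infty(\R,L^2)$. By \eqref{decay} and
\eqref{duhamel}, for every $t$ we have
$\bG_\pm f(s_j+t)\to\bG_\pm g(t)$ in the local energy seminorms. Now
\eqref{limit} and \eqref{both} follow from \eqref{two-splittings} and
\eqref{free-decay}.
\end{proof}

The functions $\beta$ obtained in this way are the \emph{omega-limit
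trajectories} of $\Psi$. We have to prove that each of them is a solitary
wave. From now on $\beta$ is fixed.

\section{Omega-limit trajectories}
\label{sect-limit}

\subsection*{Analyticity in time}

\begin{proposition}\label{prop-analytic}
There is $\sigma=\sigma(R)>0$ such that $\beta$ extends to a bounded
function on $B_R\times\{t\in\C:|\Im t|<2\sigma\}$ that is holomorphic
in $t$.
\end{proposition}

\begin{proof}
By \eqref{both} and Lemma~\ref{lemma-gain},
$\norm{\beta}_{5,L^\infty}<\infty$. Hence $\norm{g}_{5/3,L^\infty}<\infty$,
and $\beta$ is bounded on $B_R\times\R$ by \eqref{est-sup}. Set
\[
c_n=\frac1{n!}\norm{\p_t^ng}_{2,H^1} .
\]
Since $|g|+|\dot g|\le C(|\beta|+|\dot\beta|)$, the number $c_0$ is finite.
The operator $G_+$ commutes with $\p_t$. So, whenever $c_n$ is finite,
Lemma~\ref{lemma-potential} gives
\begin{equation}\label{derivatives}
\norm{\p_t^n\beta}_{\infty,H^1}\le C\,n!\,c_n,\qquad
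\norm{\p_t^{n+1}\beta}_{2,H^1}\le C\,n!\,c_n .
\end{equation}
For the second bound, apply \eqref{est-energy} to $\p_t^ng$ and to
$\p_t^{n+1}g$.

Let $n\ge1$, and suppose that $c_0,\dots,c_{n-1}$ are finite. Expand
$\p_t^n(\beta\beta\bar\beta)$ by the Leibniz rule. Since $H^1(0,1)$ is an
algebra,
\[
\norm{u_1u_2u_3}_{2,H^1}
\le C\norm{u_1}_{2,H^1}\norm{u_2}_{\infty,H^1}\norm{u_3}_{\infty,H^1} .
\]
In each term take for $u_1$ a factor with the largest number of derivatives.
It has at least one, and each of the other two factors has at most $n-1$.
Hence \eqref{derivatives} yields
\[
c_n\le C_1c_{n-1}+C_1\sum_{i+j+l=n-1}c_ic_jc_l ,
\]
with $C_1$ independent of $n$. By induction, $c_n$ does not exceed the
$n$th Taylor coefficient of the solution $y(z)$ of $y=c_0+C_1z(y+y^3)$. This
solution is holomorphic near $z=0$, so $c_n\le CM^n$ for some $M$. By
\eqref{derivatives}, $|\p_t^n\beta|\le CM^nn!$ on $B_R\times\R$, and the
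Taylor series in $t$ gives the extension.
\end{proof}

Set $\beta^*(x,t)=\overline{\beta(x,\bar t)}$. By analytic continuation,
equation \eqref{KG} holds for $\beta$ and for $\beta^*$ in the whole strip,
with $|\psi|^2$ replaced by $\beta\beta^*$. Let $\cA=C_b(\R,\C^2)$, regarded
as a real Banach space. For $x\in B_R$ and $|s|<\sigma$, define
$U(x,s)=(U_1,U_2)\in\cA$ by
\begin{equation}\label{def-U}
U(x,s)(\tau)=\bigl(\beta(x,\tau+is),\ \beta^*(x,\tau+is)\bigr),
\qquad\tau\in\R .
\end{equation}
On holomorphic functions of $t=\tau+is$ we have $\p_s^2=-\p_t^2$. Therefore
\begin{equation}\label{elliptic}
(\Delta_x+\p_s^2)U=(m^2+V)U+a\,U_1U_2\,U .
\end{equation}
For fixed $\tau$, both $U(\tau)$ and the right-hand side are bounded,
uniformly in $\tau$. By interior elliptic estimates, $U(\tau)$ is bounded in
$W^{2,p}_{\rm loc}$ for all $p<\infty$, and hence in
$C^{1,\alpha}_{\rm loc}$ for all $\alpha<1$, uniformly in $\tau$. We take
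the continuous representative of $\beta$. The difference quotients of $U$ in
$(x,s)$ converge uniformly in $\tau$, so
\begin{equation}\label{regularity}
U\in C^{1,\alpha}_{\rm loc}\bigl(B_R\times(-\sigma,\sigma),\cA\bigr).
\end{equation}

\subsection*{Spectrum of the exterior field}

For $u\in L^\infty(\R)$, let $\Spec u$ be the support of the distribution
$\hat u(\omega)=\int e^{i\omega t}u(t)\,dt$. If $I\subset\R$ is open, a
\emph{filter in $I$} is a Schwartz function $\chi$ with
$\hat\chi\in C_0^\infty(I)$. Thus $\Spec u\cap I=\emptyset$ if and only if
$\chi*u=0$ for all filters in $I$. We write $\beta_\chi$ for the convolution
of $\beta$ with $\chi$ in time. It is continuous, and it is holomorphic in
$t$ in the same strip as $\beta$.

\begin{definition}
The \emph{exterior spectrum} of $\beta$ is
$\Sigma=\overline{\bigcup_{x\in\Omega}\Spec\beta(x,\cdot)}$.
\end{definition}

The second part of the next lemma is a version of Rellich's uniqueness
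theorem.

\begin{lemma}\label{lemma-exterior}
\begin{enumerate}
\item
If $\beta_\chi(x,\cdot)=0$ for all $x$ in a nonempty open subset of
$\Omega$, then $\beta_\chi(x,\cdot)=0$ for all $x\in\Omega$.
\item
$\Sigma\subset[-m,m]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $x\in\Omega$, the function $\beta_\chi(x,\tau+is)$ is annihilated by
$\Delta_x+\p_s^2-m^2$. Hence $\beta_\chi(\cdot,\tau)$ is real-analytic on
the connected set $\Omega$.

(ii) We work with distributions on $\{\omega>m\}$, where
$k=\sqrt{\omega^2-m^2}$ is smooth and positive. For $x\ne0$, the kernel
$G_\pm(x,\cdot)$ is a finite measure, and on this set its Fourier transform
equals $e^{\pm ik|x|}/(4\pi|x|)$. Let $Y$ be a spherical harmonic of degree
$l$, and let $|y|<R<r$. The addition theorem \cite[Chapter~2]{CK} gives
\[
\int_{S^2}\frac{e^{\pm ik|r\theta-y|}}{4\pi|r\theta-y|}\,Y(\theta)\,d\theta
=\pm ik\,h_l^\pm(kr)\,j_l(k|y|)\,Y(y/|y|).
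\]
Here $j_l$ is the spherical Bessel function and $h_l^\pm$ are the spherical
Hankel functions, so that $h_l^++h_l^-=2j_l$. Introduce the distribution
\[
c(\omega)=\int_Kj_l(k|y|)\,Y(y/|y|)\,\hat g(y,\omega)\,dy .
\]
It is well defined because $g$ is bounded, and it does not depend on $r$. By
\eqref{both},
\[
\int_{S^2}\hat\beta(r\theta,\omega)Y(\theta)\,d\theta
=ik\,h_l^+(kr)\,c(\omega)=-ik\,h_l^-(kr)\,c(\omega).
\]
Hence $j_l(kr)c(\omega)=0$ for all $r>R$. Near any given $\omega$ we can
choose $r$ so that $j_l(kr)\ne0$. Therefore $c=0$. Since $Y$ is arbitrary,
$\beta_\chi(x,\cdot)=0$ for $|x|>R$ and for every filter in $(m,\infty)$. By
(i), this holds for all $x\in\Omega$. The same argument for $\bar\beta$
covers $\omega<-m$.
\end{proof}

\subsection*{Spectral identity on the surface}

We now state the regularity theorem for interfaces, in the form in which it
will be used. Its proof is given in Appendix~\ref{sect-interfaces}.

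\begin{theorem}\label{theorem-interface}
Let $Z\subset\R^n$, $n\ge3$, be open. Let $\cK$ be a relatively closed
subset of $Z$ that meets every ball centered in $\cK$ in a set of positive
measure. Assume that its boundary $\p\cK$ relative to $Z$ contains no
analytic point. Let $\cA$ be a real Banach space, let $N_\pm:\cA\to\cA$ be
continuous polynomial maps, and let $U\in C^{1,\alpha}_{\rm loc}(Z,\cA)$,
$0<\alpha<1$, satisfy
\begin{equation}\label{system}
\Delta U=N_+(U)\one_\cK+N_-(U)\one_{Z\setminus\cK}
\end{equation}
in the sense of distributions. Let $\ell\in\cA^*$ and $w=\ell(U)$.
\begin{enumerate}
\item If $w=0$ on $\p\cK$, then $\nabla w=0$ on $\p\cK$.
\item If $w=0$ on $Z\setminus\cK$, then $\ell(N_+(U))=0$ on $\p\cK$.
\end{enumerate}
\end{theorem}

By \eqref{elliptic}, \eqref{regularity} and Assumption~\ref{assumption-a},
the theorem applies to the function \eqref{def-U} with $n=4$,
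\begin{equation}\label{cylinder}
Z=\cO'\times(-\sigma,\sigma),\qquad \cK=(K\cap\cO')\times(-\sigma,\sigma),
\end{equation}
where $\cO'\subset\cO$ is any open ball, and
\[
N_+(U)=(m^2+V_0)U+a_0U_1U_2\,U,\qquad N_-(U)=m^2U .
\]
Indeed, suppose that $(x_0,s_0)$ were an analytic point of $\p\cK$. The
hypersurface $\p\cK$ contains the direction of the $s$-axis, so it is
transversal to $\{s=s_0\}$. Then $x_0$ would be an analytic point of
$\Gamma$.

We use the functionals associated with filters:
\begin{equation}\label{functional}
\ell(U)=\Re\int_\R\chi(-\tau)U_1(\tau)\,d\tau,
\qquad\text{so that}\qquad
w(x,s)=\Re\beta_\chi(x,is).
\end{equation}
The filters in a given open set are invariant under translations and under
multiplication by $i$. Hence, if $\Re(\chi*u)(0)=0$ for all of them, then
$\chi*u=0$ for all of them.

\begin{proposition}\label{prop-identity}
For every nonempty relatively open set $\Gamma'\subset\Gamma$,
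\begin{equation}\label{identity}
\overline{\bigcup_{x\in\Gamma'}\Spec\beta(x,\cdot)}=\Sigma .
\end{equation}
\end{proposition}

\begin{proof}
Since $\Gamma\subset\overline\Omega$ and $\beta_\chi$ is continuous, the
left-hand side is contained in $\Sigma$. Conversely, let $I$ be the
complement of the left-hand side, and let $\chi$ be a filter in $I$. Choose
a ball $\cO'\subset\cO$ centered in $\Gamma'$ with
$\Gamma\cap\cO'\subset\Gamma'$. We use the notation \eqref{cylinder} and
\eqref{functional}.

For $x\in\Gamma'$, the function $\beta_\chi(x,\cdot)$ vanishes on $\R$, and
hence in the strip. So $w=0$ on $\p\cK$. By
Theorem~\ref{theorem-interface}~(i), also $\nabla w=0$ on $\p\cK$.

If a continuous real function $u\in H^1_{\rm loc}(Z)$ vanishes on $\p\cK$,
then $\nabla(u\one_{Z\setminus\cK})=\one_{Z\setminus\cK}\nabla u$. To see
this, approximate $u$ by the functions $(|u|-\eps)_+\sgn u$, which vanish
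near $\p\cK$. We apply this fact to $w$ and to its first derivatives. It
follows that $\tilde w=w\one_{Z\setminus\cK}$ satisfies
\[
\Delta\tilde w=\one_{Z\setminus\cK}\,\Delta w=m^2\tilde w
\qquad\text{in }Z .
\]
Thus $\tilde w$ is real-analytic. It vanishes on $\cK$, which has positive
measure, so $\tilde w=0$. This holds for all filters in $I$. Hence
$\beta_\chi(x,\cdot)=0$ for $x\in\cO'\setminus K$, which is a nonempty open
subset of $\Omega$. By Lemma~\ref{lemma-exterior}~(i),
$I\cap\Sigma=\emptyset$.
\end{proof}

\section{Reduction to one frequency}
\label{sect-spectral}

We prove in three steps that $\beta$ is a solitary wave.

\subsection*{Step 1}

On $\Gamma$, the cubic term produces no frequency that is absent from the
exterior field.

\begin{proposition}\label{prop-inclusion}
For every $x\in\Gamma$,
\begin{equation}\label{inclusion}
\Spec\bigl(|\beta|^2\beta\bigr)(x,\cdot)\subset\Sigma .
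\end{equation}
\end{proposition}

\begin{proof}
Let $\chi$ be a filter in $\R\setminus\Sigma$. We use \eqref{cylinder} and
\eqref{functional} with $\cO'=\cO$. Since $\cO\setminus K\subset\Omega$, we
have $w=0$ on $Z\setminus\cK$, and by continuity on $\p\cK$.
Theorem~\ref{theorem-interface}~(ii) gives, at the point $(x,0)$,
\[
0=\ell(N_+(U))=(m^2+V_0)w+a_0\,\ell(U_1U_2U)
=a_0\Re\bigl(\chi*(|\beta|^2\beta)\bigr)(x,0).
\]
As $a_0\ne0$ and $\chi$ is arbitrary, \eqref{inclusion} follows.
\end{proof}

\subsection*{Step 2}

Here we use the following result (see \cite{Titchmarsh} and
\cite[Theorem~4.3.3]{Hormander}), in the manner of \cite{KK07}.

\begin{theorem}[Titchmarsh]
For nonzero compactly supported distributions $\mu_1,\mu_2$ on $\R$,
\[
\max\supp(\mu_1*\mu_2)=\max\supp\mu_1+\max\supp\mu_2 .
\]
\end{theorem}

Let $u\in L^\infty(\R)$ have nonempty compact spectrum. Since
$\Spec\bar u=-\Spec u$, the theorem gives
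\begin{equation}\label{cubic}
\max\Spec\bigl(|u|^2u\bigr)=2\max\Spec u-\min\Spec u .
\end{equation}

\begin{proposition}\label{prop-point}
There is $\omega\in[-m,m]$ such that $\Sigma\subset\{\omega\}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma-exterior}~(ii), $\Sigma$ is a compact subset of
$[-m,m]$. Suppose that it has more than one point. Set
\[
\nu_-=\min\Sigma,\qquad \nu_+=\max\Sigma,\qquad d=(\nu_+-\nu_-)/3>0 .
\]
Let $\Gamma'$ be the set of $x\in\Gamma$ for which $\Spec\beta(x,\cdot)$
meets $(\nu_+-d,\infty)$. It is relatively open, because the functions
$\beta_\chi$ are continuous. It is nonempty by
Proposition~\ref{prop-identity} applied to $\Gamma$. Applying the same
proposition to $\Gamma'$, we find $x\in\Gamma'$ such that
$u=\beta(x,\cdot)$ satisfies
\[
\Spec u\subset\Sigma,\qquad \max\Spec u>\nu_+-d,\qquad
\min\Spec u<\nu_-+d .
\]
By \eqref{cubic},
\[
\max\Spec\bigl(|u|^2u\bigr)>2\nu_+-\nu_--3d=\nu_+ .
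\]
This contradicts \eqref{inclusion}.
\end{proof}

\subsection*{Step 3}

A bounded function with spectrum in $\{\omega\}$ is a constant multiple of
$e^{-i\omega t}$. Hence
\begin{equation}\label{harmonic}
\beta(x,t)=\beta(x,0)e^{-i\omega t}
\end{equation}
for $x\in\Omega$. We extend this identity to all $x$.

For $h\in\R$, the function $\beta^h(x,t)=e^{i\omega h}\beta(x,t+h)$ is again
a solution of \eqref{KG}. Let $U^h$ correspond to it as in \eqref{def-U}.
Then $U^h$ and $U$ are bounded solutions of \eqref{elliptic}, and they agree
for $x\in\Omega\cap B_R$. The $\C^2$-valued function
$D(x,s)=\bigl(U^h(x,s)-U(x,s)\bigr)(0)$ belongs to $H^2_{\rm loc}$ and
satisfies
\[
|(\Delta_x+\p_s^2)D|\le C|D|\qquad\text{in }B_R\times(-\sigma,\sigma).
\]
An $H^2_{\rm loc}$ solution of such an inequality on a connected open set
vanishes identically if it vanishes on a nonempty open subset. This is the
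classical unique continuation theorem \cite{Aronszajn},
\cite[Section~17.2]{Hormander}; for vector-valued functions one adds the
Carleman estimates for the components. Therefore $D=0$. At $s=0$ this says
that $e^{i\omega h}\beta(x,h)=\beta(x,0)$ for $x\in B_R$. Since
$B_R\cup\Omega=\R^3$, the identity \eqref{harmonic} holds everywhere.

\subsection*{Conclusion of the proof of Theorem~\ref{main-theorem}}

By Proposition~\ref{prop-compact} and \eqref{harmonic}, $\beta$ is a
solitary wave. The convergence \eqref{limit} with $t=0$ proves the first
assertion of the theorem. If \eqref{main} failed, there would be a sequence
$s_j\to+\infty$ along which the infimum in \eqref{main} stays above a
positive number. This contradicts the first assertion. The last assertion
follows from the a priori bound under \eqref{coercive} and from time
reversal. \qed

\subsection*{Proof of Corollary~\ref{cor-breathers}}

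(i) Such a solution is bounded in $\E$, and $\Psi(s_j)\to\Psi(0)$ for some
sequence $s_j\to+\infty$. Hence $\Psi(0)\in\bS$, and the claim follows from
uniqueness for the Cauchy problem.

(ii) The omega-limit trajectories are real-valued. A real-valued function of
the form \eqref{harmonic} does not depend on $t$. \qed

\appendix

\section{Appendix: Analyticity of interfaces}
\label{sect-interfaces}

This appendix contains the proof of Theorem~\ref{theorem-interface}. We
suppose that the conclusion of (i) or of (ii) fails at some point of
$\p\cK$, and call these Case~(i) and Case~(ii). In each case we find an
analytic point of $\p\cK$, which is a contradiction. The argument is local,
and we decrease $\alpha$ when necessary. By \eqref{system},
$w\in W^{2,p}_{\rm loc}(Z)$ for all $p<\infty$. We write $z=(z',z_n)$ and
denote the last basis vector by $e_n$.

\subsection*{Initial regularity}

We need one result on the obstacle problem without a sign condition. The
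$C^1$ regularity of the free boundary is proved in \cite[Theorem~1.3]{ALS}.
For $C^{1,\alpha}$ regularity with a Lipschitz right-hand side, see
\cite[Theorem~1.4 and Sections~1.3 and~4]{SS} and \cite{PSU}. These
references require the zero set to be thick at the point, which is implied
by the ball condition below.

\begin{theorem}\label{theorem-obstacle}
Let $w$ be a real $W^{2,p}$ function, $p>n$, that satisfies
$\Delta w=h\one_{\{w\ne0\}}$ near a point $z_0\in\p(\supp w)$. Let $h$ be
Lipschitz, with $h(z_0)\ne0$. Suppose that $w$ vanishes on an open ball
whose boundary contains $z_0$. Then, near $z_0$, the set $\supp w$ is the
closed region on one side of a $C^{1,\alpha}$ graph, for some $\alpha>0$.
\end{theorem}

\begin{lemma}\label{lemma-defining}
After a rigid motion, and after multiplying $\ell$ by a nonzero constant,
the following holds near $0\in\p\cK$. The set $\cK$ is the closed region
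above a $C^{1,\alpha}$ graph, and there is $v\in C^{1,\alpha}(\cK)$ with
$v=0$ on $\p\cK$ and $\nabla v(0)=e_n$. In Case~(i), $v=w$. In Case~(ii),
the function $h=\ell(N_+(U))$ satisfies
\begin{equation}\label{flux}
h(0)=1,\qquad \dv\bigl((\nabla v-he_n)\one_\cK\bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Case (i).} Take a point of $\p\cK$ where $\nabla w\ne0$. The zero set
of $w$ is a $C^{1,\alpha}$ hypersurface near this point. It contains $\p\cK$
and divides a small neighborhood into two connected open parts. Each part
either lies in $\cK$ or is disjoint from it. They cannot both lie in $\cK$,
since $\cK$ is closed and the point belongs to its boundary. They cannot
both be disjoint from $\cK$, by the hypothesis on measure. So
$\cK=\{w\ge0\}$ locally, after a change of sign if necessary. It remains to
rotate and to normalize $\ell$.

\emph{Case (ii).} Since $w$ vanishes on the open set $Z\setminus\cK$,
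equation \eqref{system} gives $\Delta w=h\one_\cK$, where
$h\in C^{1,\alpha}_{\rm loc}$. By assumption, $h\ne0$ at some point of
$\p\cK$. Take a point outside $\cK$ very close to it, and let $z_0$ be a
nearest point of $\cK$. Then $h(z_0)\ne0$, and $z_0$ lies on the boundary of
an open ball disjoint from $\cK$.

We have $\Delta w=0$ almost everywhere on $\{w=0\}$. Hence, near $z_0$, the
sets $\cK$ and $\{w\ne0\}$ differ by a null set, and $\supp w=\cK$ by the
hypothesis on measure. So Theorem~\ref{theorem-obstacle} applies. We move
$z_0$ to the origin, make $e_n$ the interior normal there, and normalize
$\ell$ so that $h(0)=1$.

Each derivative $\p_iw$ is continuous, lies in $H^1_{\rm loc}$, and vanishes
on $\p\cK$. In the interior of $\cK$ it solves $\Delta\p_iw=\p_ih$. By
\cite[Corollary~8.36]{GT}, it is $C^{1,\alpha}$ up to $\p\cK$. Its
tangential derivatives vanish, so $\p_j\p_iw(0)=0$ for $j<n$ and all $i$.
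Consequently $\p_n^2w(0)=h(0)=1$. Thus $v=\p_nw$ has the required
properties. Equation \eqref{flux} is the derivative of
$\Delta w=h\one_\cK$ with respect to $z_n$.
\end{proof}

\subsection*{Hodograph transform}

We use twice the following rule for a bi-Lipschitz change of variables
$\Theta$ with positive Jacobian:
\begin{equation}\label{piola}
\dv\mathbf j=b
\quad\Longrightarrow\quad
\dv\bigl(\det D\Theta\,(D\Theta)^{-1}\,\mathbf j\circ\Theta\bigr)
=\det D\Theta\;b\circ\Theta .
\end{equation}
For bounded $\mathbf j$ and $b$, it follows by changing variables in the
weak formulation.

The map $z\mapsto y=(z',v(z))$ takes a neighborhood of $0$ in $\cK$ onto a
neighborhood of $0$ in $\{y_n\ge0\}$. Its inverse has the form
\[
\Theta(y)=y+\xi(y)e_n,\qquad
\xi\in C^{1,\alpha},\quad\xi(0)=0,\quad\nabla\xi(0)=0 .
\]
In Case~(i), $v=w$ is defined on both sides of $\p\cK$, and we use this
definition of $\xi$ in a full neighborhood of $0$. In Case~(ii), we extend
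$\xi$ to $\{y_n<0\}$ as an even function of $y_n$. In both cases $\Theta$ is
bi-Lipschitz near $0$, and it takes $\{y_n<0\}$ to the complement of $\cK$.
Moreover,
\begin{equation}\label{graph}
\cK=\{z_n\ge\xi(z',0)\}\qquad\text{near }0 .
\end{equation}

For small $p\in\R^n$, set
\[
M(p)=(1+p_n)\,(I+e_np^T)^{-1}(I+pe_n^T)^{-1},
\qquad q(p)=\frac{|p|^2}{1+p_n} .
\]
Since $(I+e_np^T)^{-1}=I-e_np^T/(1+p_n)$, we have
\begin{equation}\label{algebra}
M(p)e_n=e_n-p+q(p)e_n,\qquad (1+p_n)(I+e_np^T)^{-1}e_n=e_n .
\end{equation}
Let $\tilde U=U\circ\Theta$. Below, $N_\pm$ means $N_+$ for $y_n>0$ and
$N_-$ for $y_n<0$. By \eqref{system} and \eqref{piola},
\begin{equation}\label{eq-U}
\dv\bigl(M(\nabla\xi)\nabla\tilde U\bigr)=(1+\p_n\xi)\,N_\pm(\tilde U).
\end{equation}

In Case~(i), $\ell(\tilde U)=y_n$. Applying $\ell$ to \eqref{eq-U} and using
\eqref{algebra}, we get
\begin{equation}\label{eq-i}
\Delta\xi=\p_n\bigl(q(\nabla\xi)\bigr)
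-(1+\p_n\xi)\,\ell\bigl(N_\pm(\tilde U)\bigr).
\end{equation}
In Case~(ii), $v\circ\Theta=y_n$ for $y_n\ge0$. By \eqref{flux},
\eqref{piola} and \eqref{algebra}, the vector field
\[
\Bigl(-\nabla\xi
+\bigl(q(\nabla\xi)+1-\ell(N_+(\tilde U))\bigr)e_n\Bigr)\one_{\{y_n>0\}}
\]
has zero divergence in a full neighborhood of $0$. Adding its mirror image,
we get
\begin{equation}\label{eq-ii}
\Delta\xi=\p_n\bigl[q(\nabla\xi)+1-\ell(N_+(\tilde U))\bigr]_{\rm odd},
\end{equation}
where $[\,\cdot\,]_{\rm odd}$ is the odd extension in $y_n$ of the
restriction to $\{y_n>0\}$.

\subsection*{Rescaling}

Let $Q$ be the open unit ball of $\R^n$, and let $Q^\pm=Q\cap\{\pm y_n>0\}$.
Let $\cY$ be the Banach space of $(\R\times\cA)$-valued functions that are
uniformly $C^\alpha$ on each of $Q^\pm$; a jump across $\{y_n=0\}$ is
allowed. Let $\cX$ be the Banach space of continuous
$(\R\times\cA)$-valued functions on $\overline Q$ that are uniformly
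$C^{1,\alpha}$ on each of $Q^\pm$.

Put $U_0=U(0)$. For small $\eps>0$, define $X_\eps=(\xi_\eps,u_\eps)$ by
\[
\xi_\eps(y)=\eps^{-2}\xi(\eps^2y),\qquad
u_\eps(y)=\eps^{-1}\bigl(\tilde U(\eps^2y)-U_0\bigr).
\]
Then
\begin{equation}\label{small}
\norm{X_\eps}_\cX=O(\eps^{2\alpha}+\eps),\qquad\eps\to0 .
\end{equation}
Equation \eqref{eq-U} becomes
\[
\Delta u_\eps=\dv\bigl((I-M(\nabla\xi_\eps))\nabla u_\eps\bigr)
+\eps^3(1+\p_n\xi_\eps)\,N_\pm(U_0+\eps u_\eps).
\]
Equations \eqref{eq-i} and \eqref{eq-ii} become, respectively,
\begin{align*}
\Delta\xi_\eps&=\p_n\bigl(q(\nabla\xi_\eps)\bigr)
-\eps^2(1+\p_n\xi_\eps)\,\ell\bigl(N_\pm(U_0+\eps u_\eps)\bigr),\\
\Delta\xi_\eps&=\p_n\bigl[q(\nabla\xi_\eps)+1
-\ell(N_+(U_0+\eps u_\eps))\bigr]_{\rm odd} .
\end{align*}
So in either case we have a system of the form
\begin{equation}\label{abstract}
\Delta X_\eps=\dv A(\eps,X_\eps,\nabla X_\eps)+b(\eps,X_\eps,\nabla X_\eps)
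\qquad\text{in }Q .
\end{equation}
The maps $A$ and $b$ can be read off from the formulas above. They have
three properties.

\begin{itemize}
\item[(a)]
$A(\eps,X,P)$ and $b(\eps,X,P)$ are real-analytic maps from a neighborhood
of the origin in $\R\times\cY\times\cY^n$ to $\cY^n$ and $\cY$. Indeed, they
are composed of bounded multilinear operations and of inversion near $1$ in
the Banach algebra of scalar piecewise $C^\alpha$ functions.
\item[(b)]
$b(0,X,P)=0$ and $A(0,X,P)=O(\norm{P}^2)$. Here we use $M(0)=I$ and, in
Case~(ii), the normalization $\ell(N_+(U_0))=1$.
\item[(c)]
The values of $A$ and $b$ at $y$ depend only on $\eps$, on the sign of
$y_n$, and on the values of $X$ and $P$ at $y$ and at $(y',-y_n)$.
\end{itemize}

Let $\Phi_n$ be the Newtonian kernel, with $\Delta\Phi_n=\delta$. Fix
$\eta\in C_0^\infty(Q)$ with $\eta=1$ for $|y|\le1/2$.

\begin{lemma}\label{lemma-newton}
The operator $\mathcal N(A,b)=\Phi_n*\bigl(\dv(\eta A)+\eta b\bigr)$ is
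bounded from $\cY^n\times\cY$ to $\cX$.
\end{lemma}

\begin{proof}
Let first $f$ be a scalar piecewise $C^\alpha$ function. The potential
$\Phi_n*(\eta f)$ is $C^1$ on $\R^n$. We need to bound it in
$C^{2,\alpha}(Q^\pm)$. By symmetry, we may assume that $f$ is supported in
$\{y_n\ge0\}$. The bound on $Q^+$ is the half-ball estimate
\cite[Lemma~4.10]{GT}. For the bound on $Q^-$, let $f_1$ be the even
extension of $\eta f$ from $\{y_n>0\}$. It lies in $C^\alpha(\R^n)$, and
$\eta f=f_1-f_1\one_{\{y_n<0\}}$. Apply the interior estimate
\cite[Lemma~4.4]{GT} to the first term and the half-ball estimate to the
second.

For vector-valued data, apply the scalar result after composing with each
functional of norm one. The bounds are uniform in the functional. Hence the
difference quotients of $\mathcal N(A,b)$ converge in norm on $Q^\pm$, and
their limits obey the same H\"older bounds.
\end{proof}

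\subsection*{Conclusion of the proof of Theorem~\ref{theorem-interface}}

Fix a radial function $\zeta\in C_0^\infty(\{|y|<1/2\})$ with $\zeta(0)=1$.
For small $\lambda\in\R^{n-1}$, set
\[
T_\lambda(y)=y+\zeta(y)(\lambda,0),\qquad E_\lambda=DT_\lambda .
\]
This is a diffeomorphism of $Q$, equal to the identity for $|y|\ge1/2$. It
preserves $y_n$ and commutes with the reflection $y_n\mapsto-y_n$. By (c),
composition with $T_\lambda$ therefore commutes with $A$ and $b$. Also
$\norm{X\circ T_\lambda}_\cX\le C\norm{X}_\cX$, uniformly for small
$\lambda$.

For $X\in\cX$, put $P_\lambda=(E_\lambda^T)^{-1}\nabla X$ and define
\begin{align*}
A_\lambda(\eps,X)&=\nabla X
-\det E_\lambda\;E_\lambda^{-1}\bigl(P_\lambda-A(\eps,X,P_\lambda)\bigr),\\
b_\lambda(\eps,X)&=\det E_\lambda\;b(\eps,X,P_\lambda),\\
\mathcal F(\eps,\lambda,X)
&=\mathcal N\bigl(A_\lambda(\eps,X),b_\lambda(\eps,X)\bigr).
\end{align*}
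The matrix $E_\lambda$ is affine in $\lambda$, and $E_0=I$. By (a) and
Lemma~\ref{lemma-newton}, $\mathcal F$ is a real-analytic map from a
neighborhood of the origin in $\R\times\R^{n-1}\times\cX$ to $\cX$. By (b),
$D_X\mathcal F(0,0,0)=0$. We can therefore apply the analytic implicit
function theorem to the equation
\begin{equation}\label{fixed-point}
H=\mathcal F(\eps,\lambda,X+H)-\mathcal F(\eps,0,X).
\end{equation}
There is $r>0$ such that, for all sufficiently small $(\eps,\lambda,X)$,
this equation has exactly one solution $H\in\cX$ with $\norm{H}_\cX<r$. This
solution $H(\eps,\lambda,X)$ is real-analytic in its arguments.

Now let $X_\eps^\lambda=X_\eps\circ T_\lambda$. Applying \eqref{piola} to
\eqref{abstract}, with $\mathbf j=\nabla X_\eps-A$ and with $T_\lambda$ in
place of $\Theta$, we obtain
\[
\Delta X_\eps^\lambda
=\dv A_\lambda(\eps,X_\eps^\lambda)+b_\lambda(\eps,X_\eps^\lambda).
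\]
Subtract the same equation with $\lambda=0$. The difference
$X_\eps^\lambda-X_\eps$ is supported in $\{|y|\le1/2\}$. By (c), so are
\[
A_\lambda(\eps,X_\eps^\lambda)-A_0(\eps,X_\eps)
\qquad\text{and}\qquad
b_\lambda(\eps,X_\eps^\lambda)-b_0(\eps,X_\eps).
\]
These two differences are thus unchanged by multiplication by $\eta$. A
compactly supported function is the convolution of $\Phi_n$ with its
Laplacian. Hence $X_\eps^\lambda-X_\eps$ solves \eqref{fixed-point} with
$X=X_\eps$.

The norm of this solution is at most $(C+1)\norm{X_\eps}_\cX$. By
\eqref{small}, we can fix $\eps>0$ so small that the uniqueness statement
applies for all small $\lambda$. Then
\[
X_\eps\circ T_\lambda=X_\eps+H(\eps,\lambda,X_\eps).
\]
Evaluate the first component at $y=0$. Since $T_\lambda(0)=(\lambda,0)$, the
function $\lambda\mapsto\xi_\eps(\lambda,0)$ is real-analytic near $0$. By
\eqref{graph}, the origin is an analytic point of $\p\cK$. This
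contradiction proves the theorem. \qed

\begin{thebibliography}{99}

\bibitem{ALS}
J.~Andersson, E.~Lindgren, H.~Shahgholian,
Optimal regularity for the no-sign obstacle problem,
\emph{Comm. Pure Appl. Math.} \textbf{66} (2013); arXiv:1105.0717.

\bibitem{Angenent}
S.~Angenent, Nonlinear analytic semiflows,
\emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{115} (1990).

\bibitem{Aronszajn}
N.~Aronszajn, A unique continuation theorem for solutions of elliptic
partial differential equations or inequalities of second order,
\emph{J. Math. Pures Appl.} \textbf{36} (1957).

\bibitem{BC}
D.~Bambusi, S.~Cuccagna, On dispersion of small energy solutions to the
nonlinear Klein Gordon equation with a potential,
\emph{Amer. J. Math.} \textbf{133} (2011).

\bibitem{BRS}
N.~Burq, G.~Raugel, W.~Schlag, Long time dynamics for damped Klein--Gordon
equations, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{50} (2017).

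\bibitem{CHLV}
F.~Cakoni, N.~Hovsepyan, M.~Lassas, M.~S.~Vogelius, On the lack of external
response of a nonlinear medium in the second-harmonic generation process,
arXiv:2401.00998.

\bibitem{CV}
F.~Cakoni, M.~S.~Vogelius, Singularities almost always scatter: regularity
results for non-scattering inhomogeneities,
\emph{Comm. Pure Appl. Math.} \textbf{76} (2023); arXiv:2104.05058.

\bibitem{CK}
D.~Colton, R.~Kress, \emph{Inverse Acoustic and Electromagnetic Scattering
Theory}, 3rd ed., Springer, 2013.

\bibitem{Comech}
A.~Comech, Solutions with compact time spectrum to nonlinear Klein--Gordon
and Schr\"odinger equations and the Titchmarsh theorem for partial
convolution, \emph{Arnold Math. J.} \textbf{5} (2019); arXiv:1810.09047.

\bibitem{DKM}
T.~Duyckaerts, C.~Kenig, F.~Merle, Classification of radial solutions of the
focusing, energy-critical wave equation,
\emph{Camb. J. Math.} \textbf{1} (2013).

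\bibitem{GT}
D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations
of Second Order}, 2nd ed., Springer, 1983.

\bibitem{HR}
J.~K.~Hale, G.~Raugel, Regularity, determining modes and Galerkin methods,
\emph{J. Math. Pures Appl.} \textbf{82} (2003).

\bibitem{Hormander}
L.~H\"ormander, \emph{The Analysis of Linear Partial Differential
Operators}, vols.~I and~III, Springer, 1983 and 1985.

\bibitem{JL}
R.~Joly, C.~Laurent, Stabilization for the semilinear wave equation with
geometric control condition, \emph{Anal. PDE} \textbf{6} (2013).

\bibitem{KN}
D.~Kinderlehrer, L.~Nirenberg, Regularity in free boundary problems,
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} \textbf{4} (1977).

\bibitem{KNS}
D.~Kinderlehrer, L.~Nirenberg, J.~Spruck, Regularity in elliptic free
boundary problems.~I, \emph{J. Analyse Math.} \textbf{34} (1978).

\bibitem{KRS}
H.~Koch, A.~R\"uland, W.~Shi, Higher regularity for the fractional thin
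obstacle problem, arXiv:1605.06662.

\bibitem{KK07}
A.~I.~Komech, A.~A.~Komech, Global attractor for a nonlinear oscillator
coupled to the Klein--Gordon field,
\emph{Arch. Ration. Mech. Anal.} \textbf{185} (2007).

\bibitem{KK09}
A.~I.~Komech, A.~A.~Komech, Global attraction to solitary waves for
Klein--Gordon equation with mean field interaction,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{26} (2009);
arXiv:0708.1131.

\bibitem{KK10}
A.~I.~Komech, A.~A.~Komech, On global attraction to solitary waves for the
Klein--Gordon field coupled to several nonlinear oscillators,
\emph{J. Math. Pures Appl.} \textbf{93} (2010); arXiv:math/0702660.

\bibitem{Kopylova}
E.~Kopylova, On global attraction to solitary waves for the Klein--Gordon
equation with concentrated nonlinearity,
\emph{Nonlinearity} \textbf{30} (2017); arXiv:1611.09882.

\bibitem{MSW}
G.~Mavrogiannis, A.~Soffer, X.~Wu, Decomposition of global solutions for a
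class of nonlinear wave equations, arXiv:2409.05272.

\bibitem{PSU}
A.~Petrosyan, H.~Shahgholian, N.~Uraltseva, \emph{Regularity of Free
Boundaries in Obstacle-Type Problems}, Amer. Math. Soc., 2012.

\bibitem{SS}
M.~Salo, H.~Shahgholian, Free boundary methods and non-scattering phenomena,
\emph{Res. Math. Sci.} \textbf{8} (2021); arXiv:2106.15154.

\bibitem{Segal}
I.~Segal, Non-linear semi-groups, \emph{Ann. of Math.} \textbf{78} (1963).

\bibitem{Sigal}
I.~M.~Sigal, Non-linear wave and Schr\"odinger equations.~I. Instability of
periodic and quasiperiodic solutions,
\emph{Comm. Math. Phys.} \textbf{153} (1993).

\bibitem{SW}
A.~Soffer, M.~I.~Weinstein, Resonances, radiation damping and instability in
Hamiltonian nonlinear wave equations,
\emph{Invent. Math.} \textbf{136} (1999).

\bibitem{SofferWu}
A.~Soffer, X.~Wu, On the large time asymptotics of Klein--Gordon type
equations with general data, preprint, 2022.

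\bibitem{Tao}
T.~Tao, A (concentration-)compact attractor for high-dimensional non-linear
Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} \textbf{4} (2007).

\bibitem{Titchmarsh}
E.~C.~Titchmarsh, The zeros of certain integral functions,
\emph{Proc. London Math. Soc.} \textbf{25} (1926).

\bibitem{Williams}
S.~A.~Williams, Analyticity of the boundary for Lipschitz domains without
the Pompeiu property, \emph{Indiana Univ. Math. J.} \textbf{30} (1981).

\end{thebibliography}

\end{document}
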